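\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\let\eps=\varepsilon
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fU}{\mathfrak U}
\newcommand{\bh}{\mathbf h}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Correlation functions for regular covers of hyperbolic flows]
{Asymptotic expansion of correlation functions for arbitrary regular covers of hyperbolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand correlation functions to all orders on every regular cover of a contact Anosov flow or of a finite horizon Sinai billiard, for observables of any positive Sobolev regularity. If the deck group has polynomial growth of degree $D$, the expansion is in the powers $t^{-D/2-k}$. For all other groups, correlations decay faster than any power. For observables that are smooth along the flow, we also treat all Gibbs measures of transitive Anosov flows whose strong foliations are not jointly integrable.
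\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setup}
Let $\Phi_t$ be a flow on a compact connected manifold $\Omega$ which preserves a probability measure $\mu$. Let $\tilde\Omega$ be a connected regular cover of $\Omega$ with deck group $\Gamma$, and let $\tilde\Phi_t$ and $\tilde\mu$ be the lifts of the flow and of the measure. For real observables $f,g$ put
$$C_t(f,g)=\int_{\tilde\Omega}f\cdot g\circ\tilde\Phi_t\,d\tilde\mu .$$
The group $\Gamma$ is finitely generated. Let $|\gamma|$ be a word length, $V(n)=\#\{\gamma:|\gamma|\le n\}$, and let $D=\lim\log V(n)/\log n$ be the growth degree. By Gromov's theorem \cite{Gr,DW}, either $D=\infty$, or $D$ is an integer and $\Gamma$ has a torsion-free nilpotent subgroup of finite index. For instance $D=d$ for $\Z^d$, and $D=4$ for the discrete Heisenberg group. We look for expansions
\begin{equation}\label{goal}
C_t(f,g)=\sum_{k=0}^K\mathfrak C_k(f,g)\,t^{-\frac D2-k}+o\big(t^{-\frac D2-K}\big),\qquad t\to+\infty .
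\end{equation}
The counterpart of \eqref{goal} for $D=\infty$ is $C_t(f,g)=O(t^{-\infty})$, that is, $O(t^{-n})$ for every $n$.

Dolgopyat, N\'andori and P\`ene \cite[Theorems 3.1 and 4.1]{DNP} proved \eqref{goal} for the finite horizon Lorentz gas and for geodesic flows in negative curvature. They assume that $\Gamma=\Z^d$, and that $f,g$ are H\"older and one of them is $C^\infty$ along the flow. Our main results, Theorems \ref{thm:bill} and \ref{thm:contact}, remove both restrictions, for Sinai billiards and for all contact Anosov flows.
\begin{itemize}
\item The deck group is arbitrary. If $D<\infty$, then \eqref{goal} holds and $\mathfrak C_0(f,g)$ is a positive multiple of $\tilde\mu(f)\tilde\mu(g)$. If $D=\infty$, then $C_t(f,g)=O(t^{-\infty})$.
\item The observables need only have the Sobolev regularity $H^\eta$, where $\eta>0$ is arbitrary and does not depend on $K$. Indicators of balls are allowed. Mere continuity is not enough (Appendix \ref{app:cont}).
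\item For compactly supported observables we expand $C_t(f,g\circ\gamma^{-1})$ uniformly in $\gamma$. This is a mixing local limit theorem with all Edgeworth corrections.
\end{itemize}
Theorem \ref{thm:anosov} keeps the smoothness along the flow. In return it applies to every regular cover and every Gibbs measure of a transitive Anosov flow whose strong foliations are not jointly integrable.

\subsection{Related results}
On abelian covers, see \cite{OP} for the leading term and \cite{Pe} for expansions for the billiard map. Ceki\'c, Lefeuvre and Mu\~noz-Thon \cite{CLM} extended \cite{DNP} to abelian covers of volume preserving Anosov flows and of their compact extensions (we do not consider the latter). The regularity which they require grows with $K$, and they leave other equilibrium states open. Expansions for Anosov representations are obtained in \cite{GLW}. In infinite horizon the leading term contains a logarithm \cite{PT}, so \eqref{goal} fails. For finite $\Gamma$, the exponential bounds of \cite{Li,BDL} are stronger than ours.

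For non-abelian extensions of Gibbs--Markov maps there are Kesten type criteria \cite{St}, ratio limit theorems \cite{GT1} and a local limit theorem for groups of dihedral type \cite{GT2}. Katsuda \cite{Ka} uses representation theory to expand heat kernels on nilpotent covers, and counting functions of closed geodesics on hyperbolic surfaces. He leaves open the case of variable curvature and the analysis of transfer operators with nilpotent twists. To our knowledge, in variable curvature or for billiards, even the leading term of \eqref{goal} was unknown for groups that are not virtually abelian.

Much more is known about random walks on nilpotent groups \cite{Al,DH,BB,Na}, and we borrow from that theory. The correctors and the limiting heat kernel below come from homogenization, as in the work of Alexopoulos \cite{Al}. Gaining smoothness along the central series is close in spirit to \cite{DH,BB}. The passage from volume growth to decay goes back to Varopoulos \cite{VSC}. On the dynamical side, finite memory approximations and the use of the temporal distance are due to Chernov \cite{Ch} and Dolgopyat \cite{Do}. As in \cite{DNP}, we regard the flow time as one more coordinate of the cocycle.

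\subsection{Layout of the paper}
Section \ref{sec:abs} contains the abstract results. We never decompose $\ell^2(\Gamma)$ into irreducible representations. Instead, the Poincar\'e inequalities \eqref{P1}, \eqref{P2} and a commutator argument show that the observables can be smoothed on the scale $t^\eps$ at the cost $O(t^{-\infty})$. On that scale a formal perturbation series gives approximate solutions of any accuracy. Section \ref{sec:bill} deals with billiards and Section \ref{sec:geo} with Anosov flows. The heat kernel estimates are in Appendix \ref{app:heat}.

\section{Abstract results}\label{sec:abs}

\subsection{Notations}\label{sec:not}
The letters $C$ and $c$ denote positive constants which may change from line to line.

\emph{Symbolic systems.} Let $A$ be a finite or countable alphabet, $X=A^{\{0,1,\dots\}}$ and $Y=A^{\Z}$. Let $T$ be the shift on either space. Functions on $X$ are also viewed as functions on $Y$. Fix $\theta\in(0,1)$ and put $d_\theta(y,y')=\theta^{\min\{|n|:\,y_n\ne y'_n\}}$ on both spaces. The cylinder of a word $v$ is $[v]$. The point $[y,y']$ agrees with $y$ at $n<0$ and with $y'$ at $n\ge0$. We consider a $T$-invariant probability measure $\nu$, a roof function $r:Y\to\R$ with Birkhoff sums $r_n$ and mean $\bar r$, and a map $\psi:A\to\Gamma$, subject to the following assumptions.
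\begin{enumerate}
\item[(H1)] The transfer operator of $(X,\nu,T)$ is $Pu(x)=\sum_aJ(ax)u(ax)$, with $J>0$ and $|\log J(ax)-\log J(ax')|\le Cd_\theta(x,x')$.
\item[(H2)] We have $r\in L^p(\nu)$ for all $p<\infty$, $r_n\ge cn-C$ for $n\ge1$, and $|r(y)-r(y')|\le Cd_\theta(y,y')$ whenever $y_0=y_0'$.
\item[(H3)] There is $\beta\ge0$ such that the temporal distance
$$\Delta(y,y')=\sum_{n\in\Z}\big(r(T^ny)-r(T^n[y,y'])-r(T^n[y',y])+r(T^ny')\big)$$
satisfies $\|e^{i\xi\Delta}-1\|_{L^2(\nu\otimes\nu)}\ge c|\xi|^{-\beta}$ for all large $|\xi|$.
\item[(H4)] $\psi(A)$ generates $\Gamma$, and $|\psi(a)|\le C\ell(a)$, where $\ell(a)=1+\sup_{[a]}|r|$.
\end{enumerate}
We call $\psi$ \emph{centered} if $\int\chi(\psi(y_0))\,d\nu=0$ for every homomorphism $\chi:\Gamma\to\R$.

By (H1), the weight $J_n(vx)$ of a word $v\in A^n$ in $P^n$ is comparable to $\nu[v]$, and $P$ has a spectral gap on $\Lip(X)$ \cite{AD}. The $n$-th term of $\Delta$ is $O(\theta^{|n|})$. Since $|e^{ij\xi\Delta}-1|\le j|e^{i\xi\Delta}-1|$, (H3) gives for all real $\xi$
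\begin{equation}\label{cramer}
\|e^{i\xi\Delta}-1\|_2\ge c\,\varpi(\xi),\qquad \varpi(\xi)=\min(|\xi|,|\xi|^{-\beta}).
\end{equation}

Let $\hat\Gamma=\Gamma\times\R$, with points $z=(\gamma,s)$ and Haar measure $dz$. Put
$$\kappa(y)=(\psi(y_0),-r(y)),\qquad \tilde T(y,z)=(Ty,z\kappa(y)),\qquad \tilde T^n(y,z)=(T^ny,z\kappa_n(y)),$$
and write $\kappa_n=(\psi_n,-r_n)$. For $\zeta\in\hat\Gamma$ and a function $f$ on $Y\times\hat\Gamma$, let $(\zeta f)(y,z)=f(y,\zeta^{-1}z)$. Let $\E_k$ be the conditional expectation given $z$ and the $y_n$ with $|n|<k$. Let $Q_\Xi$ be the projection onto the frequencies $|\xi|\le\Xi$ in the variable $s$. Our regularity condition is
\begin{equation}\label{reg}
\|f-\E_kf\|_2+\|f-Q_{e^k}f\|_2\le Ce^{-ck}\qquad(k\ge1).
\end{equation}
We call $f$ \emph{smooth in $s$} if $\|f-Q_\Xi f\|_2=O(\Xi^{-\infty})$.

\emph{Nilpotent groups.} A torsion-free nilpotent $\Gamma$ is a lattice in a simply connected nilpotent Lie group $\G$. We recall some standard facts \cite{CG,Al}. The Lie algebra has a basis $Z_1,\dots,Z_d$ with weights $w_i\ge1$ such that the $j$-th term of the lower central series is spanned by the $Z_i$ with $w_i\ge j$. It can be chosen so that the coordinates $\exp(z_1Z_1)\cdots\exp(z_dZ_d)$ identify $\G$ with $\R^d$ and $\Gamma$ with $\Z^d$. We have $D=\sum w_i$ and $|\gamma_i|\le C|\gamma|^{w_i}$.

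On $\hat\G=\G\times\R$ we add $z_0=s$, $Z_0=\partial_s$ and $w_0=1$. For real $\lambda\ne0$ let $\delta_\lambda z=(\lambda^{w_i}z_i)_i$. A function $p$ has \emph{parity} $j$ if $p\circ\delta_{-1}=(-1)^jp$. The Schwartz space is denoted by $\cS$. All our differential operators have polynomial coefficients. The operator $z^\alpha\partial^{\alpha'}$ is homogeneous of \emph{weight} $\sum w_i(\alpha'_i-\alpha_i)$, and an operator has weight $\ge j$ if all its homogeneous parts do. Left and right invariant vector fields have weight $\ge1$. Elements of the Lie algebra act as left invariant fields unless stated otherwise.

The product $\lim_{\lambda\to\infty}\delta_{1/\lambda}(\delta_\lambda z\cdot\delta_\lambda z')$ defines a stratified group $\hat\G_\infty$. For $w_i=1$, let $\bar Z_i$ be the part of weight $1$ of $Z_i$. These fields are left invariant on $\hat\G_\infty$ and generate its Lie algebra.

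\subsection{A general result for expanding systems}
Here $r$ is a function on $X$. The transfer operator of $\tilde T$ on $X\times\hat\Gamma$ is
\begin{equation}\label{L}
Lu(x,z)=\sum_aJ(ax)\,u\big(ax,z\kappa(ax)^{-1}\big).
\end{equation}
Correlations of the flow involve $\sum_nL^n=\int_0^\infty S_\tau\,d\tau$, where $S_\tau=e^{\tau(L-1)}$. We therefore study
$$c_\tau(\gamma,t)=\langle S_\tau F,\zeta G\rangle,\qquad \zeta=(\gamma,-t).$$

\begin{theorem}\label{thm:one}
Assume {\rm(H1)--(H4)}. Let $F,G\in L^2(X\times\hat\Gamma)$, where $F$ satisfies \eqref{reg} and $\sup_x\|F(x,\cdot)\|_1<\infty$. If $\beta>0$, assume that $F$ or $G$ is smooth in $s$.

{\rm(a)} If $D=\infty$, then $c_\tau(\gamma,t)=O(\tau^{-\infty})$ as $\tau\to\infty$, uniformly in $(\gamma,t)$.

{\rm(b)} Let $\Gamma$ be torsion-free nilpotent and $\psi$ centered. Assume that for every polynomial $q$ on $\hat\G$
\begin{equation}\label{mom}
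\sup_x\int|Fq|\,dz<\infty,\qquad \int Fq\,dz\in\Lip(X),\qquad Gq\in L^1 .
\end{equation}
Then there are $p_j\in\cS(\hat\G)$ of parity $j$ such that for every $n$, uniformly in $(\gamma,t)$,
$$c_\tau(\gamma,t)=\sum_{j<n}\tau^{-\frac{D+1+j}2}p_j\big(\delta_{\tau^{-1/2}}(\gamma,\bar r\tau-t)\big)+O\big(\tau^{-\frac{D+1+n}2}\big).$$
Here $p_0=h_1\int F\int G$, where $h_\sigma>0$ is a heat kernel on $\hat\G_\infty$ which does not depend on $F,G$.
\end{theorem}

In this theorem and the next two, the bounds on the remainders and on the Schwartz seminorms depend on the observables only through the constants in the assumptions. The expansion determines its terms, so it is enough to construct them for each fixed $n$.

\begin{proof}
{\bf Step 1: Fourier transform and finite memory.}
Fix a large $\tau$ and put $k=\lceil\log^2\tau\rceil$. Let $\Xi=\theta^{-k/2}$ if $\beta=0$, and $\Xi=\tau^{1/(3\beta)}$ if $\beta>0$. We call \emph{negligible} a quantity which is uniformly $O(\tau^{-\infty})$. The frequencies $|\xi|>\Xi$ contribute at most $\|F-Q_\Xi F\|_2\|G-Q_\Xi G\|_2$ to $c_\tau$, which is negligible. So let $|\xi|\le\Xi$. The constants below do not depend on $\tau$ or $\xi$.

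Let $(\rho(g)u)(\gamma)=u(\gamma g)$ be the right regular representation. At frequency $\xi$, the operator $L$ acts on $L^2(X;\ell^2(\Gamma))$ by
$$L_\xi u=P(Uu),\qquad U(x)=e^{i\xi r(x)}\rho(\psi(x_0))^{-1}.$$
Let $\mathcal V$ be the range of $\E_k$ in this space. On $\mathcal V$ consider the contractions $M=\E_kL_\xi$ and $\bar S_\sigma=e^{\sigma(M-1)}$. Let $u\in\mathcal V$. As $x$ ranges over a cylinder of length $k$, $u(ax)$ is constant and $J(ax)e^{i\xi r(ax)}$ varies by $O((1+|\xi|)\theta^kJ(ax))$. Hence $\|(L_\xi-M)u\|\le C(1+|\xi|)\theta^k\|u\|$. By \eqref{reg} and Duhamel's formula, replacing $F$ by $\E_kF$ and then $S_\tau$ by $\bar S_\tau$ causes a negligible error.

{\bf Step 2: Poincar\'e inequalities.}
For $u\in\mathcal V$ put $\bar u=\int u\,d\nu$ and
$$\cE(u)=2\,\mathrm{Re}\langle u-Mu,u\rangle=\int\|Uu-u\circ T\|^2d\nu .$$
We claim that
\begin{align}
\varpi(\xi)\|u\|&\le Ck\,\cE(u)^{1/2},\label{P1}\\
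\|u-\bar u\|+\|\rho(g)u-u\|&\le C(1+|g|)k\,\cE(u)^{1/2}\qquad(|\xi|\le1,\ g\in\Gamma).\label{P2}
\end{align}
Let $\eps=k\cE(u)^{1/2}$. By telescoping, $\|e^{i\xi r_k}\rho(\psi_k)^{-1}u-u\circ T^k\|\le\eps$. For $v\in A^k$, the function $\rho(\psi_k)^{-1}u$ has a constant value $u_v$ on $[v]$. Choose $v,v'\in A^k$ and $x,x'\in X$ independently according to $\nu$. Write $\approx$ if two quantities differ by $O(\eps)$ in mean square. Since $J_k(vx)$ is comparable to $\nu[v]$, we have $u(x)\approx e^{i\xi r_k(vx)}u_v$. Using this four times,
\begin{equation}\label{four}
u(x)\approx e^{i\xi(r_k(vx)-r_k(vx'))}u(x')\approx e^{i\xi\Delta_k}u(x),
\end{equation}
where $\Delta_k=r_k(vx)-r_k(vx')-r_k(v'x)+r_k(v'x')$.

The first relation gives $\|u(x)\|_{\ell^2}\approx\|u(x')\|_{\ell^2}$, and so $\|u(x)\|_{\ell^2}\approx\|u\|$. The second one then gives $\|u\|\,\|e^{i\xi\Delta_k}-1\|_2\le C\eps$. As $r$ is one-sided, $\Delta=\Delta_k+O(\theta^k)$ when $vx$ and $v'x'$ are the coordinates of $y$ and $y'$ from $-k$ on. The law of these coordinates is comparable to the product law. Finally $|\xi|\theta^k=o(\varpi(\xi))$, uniformly for $|\xi|\le\Xi$. Thus \eqref{cramer} gives \eqref{P1}.

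Let $|\xi|\le1$, so that $|\xi|\|u\|\le C\eps$. Since $r_k(vx)-r_k(vx')$ is bounded, \eqref{four} gives $\|u-\bar u\|\le C\eps$. Restricting the integral $\cE(u)$ to a cylinder $[a]$, we then get $\|\rho(\psi(a))^{-1}\bar u-\bar u\|\le C_a\eps$. Finitely many $\psi(a)$ generate $\Gamma$, and \eqref{P2} follows.

{\bf Step 3: Large frequencies and large groups.}
We have $\frac d{d\sigma}\|\bar S_\sigma u\|^2=-\cE(\bar S_\sigma u)$. So \eqref{P1} gives $\|\bar S_\tau\|\le\exp(-c\tau\varpi(\xi)^2/k^2)$, which is negligible for $\tau^{-1/3}\le|\xi|\le\Xi$. From now on $|\xi|\le\tau^{-1/3}$.

Let $D=\infty$. Let $F_\xi$ be the Fourier transform of $F$ in $s$, and $u=\bar S_\sigma\E_kF_\xi$. The norms of $u$ in $L^1(X;\ell^1)$ and in $\mathcal V$ are at most $\sup_x\|F(x,\cdot)\|_1$. The average of $\rho(g)\bar u$ over $|g|\le m$ has $\ell^2$ norm at most $V(m)^{-1/2}\|\bar u\|_{\ell^1}$. So \eqref{P2} gives $\|u\|^2\le Cm^2k^2\cE(u)+C/V(m)$. By Gronwall's inequality, at time $\sigma=\tau$,
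$$\|u\|^2\le C\exp\big(-c\tau/(mk)^2\big)+C/V(m).$$
The choice $m=\lceil\tau^{1/3}\rceil$ proves (a). We turn to (b).

{\bf Step 4: Differences of higher order.}
Differentiating the Poisson weights in $\bar S_\sigma=\sum_ne^{-\sigma}\sigma^nM^n/n!$ gives $\|(M-1)\bar S_\sigma\|\le\sigma^{-1/2}$. The adjoint $M^*$ defines the same form $\cE$, so $\cE(\bar S_\sigma^*u)\le2\sigma^{-1/2}\|u\|^2$. By \eqref{P2} and duality,
\begin{equation}\label{first}
\|\bar S_\sigma(\rho(g)-1)\|\le C(1+|g|)k\,\sigma^{-1/4}.
\end{equation}
Write $M=\sum_\gamma\rho(\gamma)^{-1}M_\gamma$, where $M_\gamma u=\E_kP(e^{i\xi r}1_{\{\psi=\gamma\}}u)$ commutes with $\rho$. By the Cauchy--Schwarz inequality, $\|M_\gamma\|^2\le C\nu(\psi=\gamma)$. All moments of $|\psi|$ are finite and $\Gamma$ has polynomial growth. Hence
\begin{equation}\label{Mg}
\sum_\gamma(1+|\gamma|)^p\|M_\gamma\|\le C_p\qquad\text{for all }p.
\end{equation}

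Let $\Gamma=\Gamma^{(1)}\supset\dots\supset\Gamma^{(n_0+1)}=\{e\}$ be the lower central series, $n_0\ge1$, and put $\omega_j=7^{j-n_0-1}$. A \emph{string} $\bh$ is a finite sequence of letters $h_i\in\Gamma^{(j_i)}$ with labels $j_i\le n_0$. Put
$$\nabla_\bh=(\rho(h_1)-1)(\rho(h_2)-1)\cdots,\qquad|\bh|=\sum|h_i|,\qquad\omega(\bh)=\sum\omega_{j_i}.$$
The \emph{type} of $\bh$ is the vector whose $j$-th entry counts the labels equal to $j$. We claim that for every type and every $a>0$ there is $C$ such that, for large $\tau$,
\begin{equation}\label{high}
\|\bar S_\sigma\nabla_\bh\|\le C(1+|\bh|)^C\tau^{-\omega(\bh)}\qquad(\sigma\ge a\tau).
\end{equation}
We use induction on the type, for the lexicographic well-ordering. The case of the empty string is trivial. Note that a factor $\rho(g)$ inside such a product can be moved to the far right, where it does not affect the norm. This conjugates the letters that it passes and keeps their labels. A letter that would receive the label $n_0+1$ equals $e$, and its term vanishes.

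First, $(g-1)(h-1)-(h-1)(g-1)=(ghg^{-1}h^{-1}-1)hg$ in the group ring. So exchanging adjacent letters with labels $i\le j$ produces an error term in which they are replaced by one letter with label $j+1$. That string has smaller type, and $\omega_{j+1}\ge\omega_i+\omega_j$. We may therefore assume that $\bh=(\bh',h)$, where $h$ has the least label $j$.

Put $m=\tau^{5\omega_j}\le\tau^{5/7}$. Then
$$\bar S_\sigma\nabla_\bh=\bar S_{\sigma-m}\nabla_{\bh'}\,\bar S_m(\rho(h)-1)+\int_0^m\bar S_{\sigma-\sigma'}[M,\nabla_{\bh'}]\,\bar S_{\sigma'}(\rho(h)-1)\,d\sigma'.$$
The first term satisfies \eqref{high} by induction and \eqref{first}, because $km^{-1/4}\le C\tau^{-\omega_j}$. In the second term,
$$[M,\nabla_{\bh'}]=\sum_\gamma\big(\rho(\gamma)^{-1}\nabla_{\bh'}\rho(\gamma)-\nabla_{\bh'}\big)\rho(\gamma)^{-1}M_\gamma .$$
Expand the difference one letter at a time, using $\gamma^{-1}h_i\gamma-h_i=(\gamma^{-1}h_i\gamma h_i^{-1}-1)h_i$. Each resulting string $\bh''$ has the labels of $\bh'$, with one of them raised by $1$. So it has smaller type than $\bh$, and
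$$\omega(\bh'')\ge\omega(\bh')+6\omega_j,\qquad|\bh''|\le C(|\bh|+|\gamma|).$$
By induction and \eqref{Mg}, the integral is at most $C(1+|\bh|)^Cm\,\tau^{-\omega(\bh')-6\omega_j}$. This proves \eqref{high}.

{\bf Step 5: Smoothing.}
Take an even $\varphi\in\cS(\R)$ such that $0\le\hat\varphi\le1$, $\hat\varphi=1$ near $0$, and $\hat\varphi$ is supported in $(-\pi,\pi)$. Put
\begin{equation}\label{phi}
\phi_R(z)=\prod_{i=0}^dR^{-w_i}\varphi(R^{-w_i}z_i),\qquad (F*\phi_R)(x,z)=\int_{\hat\Gamma}F(x,z')\phi_R(z'^{-1}z)\,dz',
\end{equation}
and let $R=\tau^{\omega_1/(2n_0)}$. Note that $F*\phi_R$ is defined on all of $X\times\hat\G$. On $\hat\Gamma$, at frequency $\xi$, this convolution acts as $\hat\varphi(R\xi)K_d\cdots K_1$, where
$$K_i=\sum_{m\in\Z}R^{-w_i}\varphi(R^{-w_i}m)\rho(e_i)^{-m}=\hat\varphi\big(R^{w_i}\arg\rho(e_i)\big),\qquad e_i=\exp Z_i\in\Gamma,$$
by Poisson summation. It is a contraction commuting with $\E_k$ and $Q_\Xi$, so the reductions of Steps 1 and 3 apply to $F*\phi_R$ too. For $|\xi|\le\tau^{-1/3}$ we have $\hat\varphi(R\xi)=1$. For every $p$, the spectral theorem and \eqref{high} give
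$$\|\bar S_\tau(1-K_i)\|\le(CR^{w_i})^p\,\|\bar S_\tau(\rho(e_i)-1)^p\|\le C_p\tau^{-p\omega_1/2}.$$
Since $1-K_d\cdots K_1=\sum_i(1-K_i)K_{i-1}\cdots K_1$, replacing $F$ by $F*\phi_R$ changes $c_\tau$ by a negligible amount. We now return to the original semigroup $S_\tau$.

{\bf Step 6: The effective generator.}
Let $\fU$ be the algebra of left invariant differential operators on $\hat\G$, and $I$ the ideal generated by the vector fields. Elements of $I^j$ have weight $\ge j$. Fix $N\ge3$. The algebra $\fU_N=\fU/I^N$ is finite dimensional. We let it act on functions through a fixed linear section $\fU_N\to\fU$ with $1\mapsto1$. An element $\Upsilon$ of $\mathcal B=\Lip(X)\otimes\fU_N$ sends $u\in\cS$ to the function $(\Upsilon u)(x,z)=(\Upsilon(x)u)(z)$.

Formula \eqref{L} defines $L$ on bounded functions on $X\times\hat\G$. Put $\mathcal A=L-1-\bar rZ_0$. Then $e^{\sigma\mathcal A}$ contracts the supremum norm, and $S_\sigma u(x,\gamma,s)=e^{\sigma\mathcal A}u(x,\gamma,s+\bar r\sigma)$. With $W=-\log\kappa$, put
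$$\mathbf A\Upsilon=P(e^W\Upsilon)-\Upsilon-\bar rZ_0\Upsilon .$$
This is a bounded operator on $\mathcal B$, by (H1), (H2) and the bound $\|W(ax)\|\le C\ell(a)^C$. Taylor's formula along $W$ gives
\begin{equation}\label{taylor}
\|\mathcal A(\Upsilon u)-(\mathbf A\Upsilon)u\|_\infty\le C\|\Upsilon\|\max_E\|Eu\|_\infty ,
\end{equation}
where $E$ runs over a fixed finite subset of $I^N$. The same bound holds for $(\Upsilon E')u-\Upsilon(E'u)$, for each $E'\in\fU_N$.

The operator $\mathbf A$ commutes with right multiplication by $\fU_N$. It preserves the subspaces $\Lip(X)\otimes I^j$ and acts as $P-1$ on their successive quotients. Hence its spectrum lies in $\{0\}\cup\{\mathrm{Re}<-c\}$. Let $\Pi$ be the Riesz projection at $0$, so that $\|e^{\sigma\mathbf A}(1-\Pi)\|\le Ce^{-c\sigma}$. On the quotients, $\Pi$ is integration against $\nu$. Thus it has rank $\dim\fU_N$, and $\Pi1\equiv1$ modulo $I$. Put $\Theta=(\Pi1)\,\nu(\Pi1)^{-1}$. The values of $\Theta$ are invertible, so by a dimension count the range of $\Pi$ is $\Theta\fU_N$. Since $\nu(\Theta)=1$, we get
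\begin{equation}\label{eigen}
\mathbf A\Theta=\Theta\Lambda,\qquad\Lambda=\nu\big((e^W-1)\Theta\big)-\bar rZ_0\in\fU_N .
\end{equation}
Modulo $I^2$ we have $\Lambda\equiv-\nu(\log\psi)$. This is a sum of commutators, because $\psi$ is centered. Hence $\Lambda\in I^2$, and $\Lambda\equiv\sum_{w_i=w_j=1}c_{ij}Z_iZ_j$ modulo $I^3$, with real $c_{ij}$. The part of $\Lambda$ of weight $2$ is $\Lambda_2=\sum c_{ij}\bar Z_i\bar Z_j$.

We check that $(c_{ij})$ defines a positive definite form. Let $\lambda$ be a real linear form on the Lie algebra of $\hat\G$ which vanishes on commutators. Apply to \eqref{eigen} the homomorphism $\fU_N\to\R[\epsilon]/(\epsilon^3)$ given by $Z\mapsto\epsilon\lambda(Z)$. Let $w=\lambda(W)$, and let $1+\epsilon\vartheta+\cdots$ be the image of $\Theta$. The terms of order $\epsilon$ give $P(w+\vartheta)=\vartheta+\nu(w)$, and $\nu(\vartheta)=0$. The terms of order $\epsilon^2$ then give
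$$\sum c_{ij}\lambda(Z_i)\lambda(Z_j)=\nu\big(\tfrac12w^2+w\vartheta\big)=\tfrac12\nu\big((w+\vartheta-\vartheta\circ T)^2\big).$$
If this vanishes, then $w=\vartheta\circ T-\vartheta$ everywhere. Integration gives $\bar r\lambda(Z_0)=0$. Evaluation at the fixed points $aaa\dots$ then gives $\lambda(\log\psi(a))=0$ for all $a$. By (H4), $\lambda=0$. So Lemma \ref{lem:heat} applies to $\Lambda$. We let $h_\sigma$ be the heat kernel of $\Lambda_2$.

{\bf Step 7: The expansion.}
Expand $\phi_R(z'^{-1}z)$ by Taylor's formula along the right invariant field $\log z'$. By \eqref{mom}, uniformly on $X\times\hat\G$,
$$F*\phi_R=\sum_ia_i(x)\,B_i\phi_R(z)+O(R^{-N}).$$
The sum is finite, the $a_i\in\Lip(X)$ are moments of $F$, $a_0=\int F\,dz$, $B_0=1$, and the other operators $B_i$ have weight $\ge1$.

Consider one term $aB\phi_R$. Write $\Pi a=\Theta E$, where $E\equiv\nu(a)$ modulo $I$. Let $u(\sigma)$ be given by Lemma \ref{lem:heat}, with $u(0)=EB\phi_R$. Put
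$$v(\sigma)=\Theta u(\sigma)+\big(e^{\sigma\mathbf A}(1-\Pi)a\big)B\phi_R .$$
By \eqref{taylor}, \eqref{eigen} and \eqref{A1}, we have $v(0)=aB\phi_R+O(R^{-N})$ and $\partial_\sigma v-\mathcal Av=O(R^{-N})$. Duhamel's formula yields
$$e^{\tau\mathcal A}(aB\phi_R)=\Theta u(\tau)+O(\tau R^{-N}).$$
Given $n$, choose $N$ so large that $\tau R^{-N}\le\tau^{-(D+1+n)/2}$.

It remains to evaluate $\Theta u(\tau)$ at $(x,\zeta_\tau z)$, where $\zeta_\tau=(\gamma,\bar r\tau-t)$, and to integrate against $G(x,z)$. Apply Taylor's formula of order $n$ along $\log z$. By \eqref{A1} and \eqref{mom}, the result is $(E'u(\tau))(\zeta_\tau)+O(\tau^{-(D+1+n)/2})$, where $E'\in\fU$ and $E'\equiv\int G$ modulo $I$. A homogeneous operator of weight $i$ turns the $j$-th term of \eqref{A2} into a term of the same form, with index and parity $i+j$. Summing over the terms $a_iB_i\phi_R$, we obtain (b).
\end{proof}

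\subsection{A general result for hyperbolic systems}
Now $r$ is a function on $Y$. We call a function $f$ on $Y\times\hat\Gamma$ \emph{admissible} if it satisfies \eqref{reg}, belongs to $L^q$ for some $q>2$, and vanishes unless $|s|\le C\ell(y_0)$ and $\gamma\in\Gamma(y_0)$. Here each $\Gamma(a)$ is a set of at most $C\ell(a)$ elements, of length at most $C\ell(a)$. Put
$$C_t(f,g;\gamma)=\sum_{n\in\Z}\big\langle f,(\zeta g)\circ\tilde T^n\big\rangle,\qquad\zeta=(\gamma,-t).$$
This is the correlation, under the suspension flow on $(Y\times\hat\Gamma)/\tilde T$, of the function $\sum_nf\circ\tilde T^n$ with the $\gamma$-translate of $\sum_ng\circ\tilde T^n$.

\begin{theorem}\label{thm:two}
Assume {\rm(H1)--(H4)}. Let $f,g$ be admissible. If $\beta>0$, assume that one of them is smooth in $s$.

{\rm(a)} If $D=\infty$, then $C_t(f,g;\gamma)=O(t^{-\infty})$ uniformly in $\gamma$. If $\psi$ is not centered, then $C_t(f,g;e)=O(t^{-\infty})$.

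{\rm(b)} Let $\Gamma$ be torsion-free nilpotent and $\psi$ centered. Then there are $\Psi_j\in\cS(\G)$ of parity $j$ such that for every $n$, uniformly in $\gamma$,
\begin{equation}\label{edge}
C_t(f,g;\gamma)=\sum_{j<n}t^{-\frac{D+j}2}\Psi_j(\delta_{t^{-1/2}}\gamma)+O\big(t^{-\frac{D+n}2}\big).
\end{equation}
Moreover $\Psi_0=\bar r^{-1}\Psi\int f\int g$, where $\Psi=\int_\R h_{1/\bar r}(\cdot,s)\,ds>0$.
\end{theorem}

\begin{proof}
{\bf Step 1: Reduction to a one-sided roof.}
We use Sinai's coboundary. Fix $o\in Y$ and put $b(y)=\sum_{n\ge0}(r(T^ny)-r(T^n[o,y]))$. Then $b$ is bounded and Lipschitz for $d_{\sqrt\theta}$. The roof $r-b+b\circ T$ is a function on $X$. It satisfies (H2) with $\sqrt\theta$ and has the same $\Delta$ and $\bar r$. Replacing $r$ by it amounts to replacing $f$ by $f(y,\gamma,s+b(y))$, and likewise for $g$. This operation commutes with $Q_\Xi$. It preserves admissibility, since for every $\Xi$
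$$\|f(\cdot,s+b)-f(\cdot,s+\E_kb)\|_2\le C\Xi\theta^{k/2}\|f\|_2+2\|f-Q_\Xi f\|_2 .$$

{\bf Step 2: Reduction to one-sided observables.}
Write $f=\sum_{k\ge1}f_k$, with $f_1=\E_1f$ and $f_k=\E_kf-\E_{k-1}f$, and likewise for $g$. The $f_k$ satisfy the support condition, $\|f_k\|_2\le Ce^{-ck}$ and $\|f_k\|_q\le C$. Define functions on $X\times\hat\Gamma$ by
$$F=\sum_kF_k,\qquad F_k=L^{2k}(f_k\circ\tilde T^k),\qquad G=\sum_lg_l\circ\tilde T^l .$$
If $f_k(v,\cdot)$ is the value of $f_k(T^k\cdot,\cdot)$ on the cylinder $[v]$, then
\begin{equation}\label{Fk}
F_k(x,z)=\sum_{v\in A^{2k}}J_{2k}(vx)\,f_k\big(v,z\,\kappa_k(T^k(vx))^{-1}\big).
\end{equation}
We check the assumptions of Theorem \ref{thm:one}. The projection $Q_\Xi$ commutes with all these operations, so
$$\|F_k-Q_\Xi F_k\|_2\le C\min\big(e^{-ck},\|f-Q_\Xi f\|_2\big),$$
and similarly for the terms of $G$. When $x$ varies in a cylinder of length $m$, the weights in \eqref{Fk} change by a factor $1+O(\theta^m)$, and the arguments are translated by $O(\theta^m)$ in $s$. Hence $\|(1-\E_m)Q_\Xi F_k\|_2\le C\Xi\theta^me^{-ck}$ for $\Xi\ge1$. So $F$ satisfies \eqref{reg}, and smoothness in $s$ passes from $f$ to $F$ and from $g$ to $G$.

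Next, $\|f_k(v,\cdot)\|_1\le C\ell(v_k)\|f_k(v,\cdot)\|_2$. By the Cauchy--Schwarz inequality, for every $p$,
$$\sum_{v\in A^{2k}}\nu[v]\,\|f_k(v,\cdot)\|_1\Big(\sum_i\ell(v_i)\Big)^p\le C_pk^pe^{-ck}.$$
Together with \eqref{Fk} and the same bound for $g_l$, this gives $\sup_x\|F(x,\cdot)\|_1<\infty$ and, in the nilpotent case, \eqref{mom}.

Put $I_{k,l,n}=\langle f_k,(\zeta g_l)\circ\tilde T^n\rangle$. Then
$$C_t(f,g;\gamma)=\sum_{k,l,n}I_{k,l,n},\qquad\langle L^nF,\zeta G\rangle=\sum_{k,l}I_{k,l,n+k+l}.$$
The integrand of $I_{k,l,n}$ vanishes outside the set $Y_n=\{|t-r_n|\le C\ell(y_0)+C\ell(y_n)\}$. H\"older's inequality gives $\|f_k1_{Y_n}\|_2\le C\nu(Y_n)^c$. Taking a geometric mean with the $L^2$ bounds,
$$|I_{k,l,n}|\le Ce^{-c(k+l)}\nu(Y_n)^c .$$
Fix a large $C_1$. If $|n|\le2\sqrt t$, then on $Y_n$ some $\ell(y_j)$ with $|j|\le|n|$ exceeds $c\sqrt t$. If $n<-2\sqrt t$ or $n>C_1t$, then $\ell(y_0)+\ell(y_n)\ge c(t+|n|)$ on $Y_n$, by (H2). In all these cases $\nu(Y_n)=O((t+|n|)^{-\infty})$. The terms with $k+l>\sqrt t$ also add up to $O(t^{-\infty})$. Therefore $C_t(f,g;\gamma)=\sum_{n\ge0}\langle L^nF,\zeta G\rangle+O(t^{-\infty})$, and in this series the absolute values of the terms with $n\notin[\sqrt t,C_1t]$ add up to $O(t^{-\infty})$. The probability density $e^{-\tau}\tau^n/n!$ has mass $O(e^{-cn})$ outside $[n/2,2n]$. Hence
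\begin{equation}\label{int}
C_t(f,g;\gamma)=\int_{\sqrt t/2}^{2C_1t}c_\tau(\gamma,t)\,d\tau+O(t^{-\infty}).
\end{equation}
This proves the first claim of (a).

Suppose that $\nu(\chi\circ\psi)\ne0$ and $\gamma=e$. Then we may add the condition $|\chi(\psi_n)|\le C\ell(y_0)+C\ell(y_n)$ to the definition of $Y_n$. As $P(\chi\circ\psi)\in\Lip(X)$, the function $\chi\circ\psi-\nu(\chi\circ\psi)$ is a reverse martingale difference plus a bounded coboundary. Burkholder's inequality gives $\|\chi(\psi_n)-n\nu(\chi\circ\psi)\|_p\le C_p\sqrt n$ for all $p$. So $\nu(Y_n)=O(n^{-\infty})$, and the second claim follows.

{\bf Step 3: Integrating over $\tau$.}
Insert Theorem \ref{thm:one}(b) into \eqref{int}, with so many terms that the remainder contributes $O(t^{-(D+n)/2})$. Put $\eps=t^{-1/2}$ and $\bar r\tau=t(1+\eps s)$. Since $p_j\in\cS$, the range $|\eps s|>1/2$ contributes $O(t^{-\infty})$. The $j$-th term becomes
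$$\frac{\eps^{D+j}}{\bar r}\int_{|\eps s|\le1/2}\lambda^{D+1+j}\,p_j\big(\delta_\lambda(\delta_\eps\gamma,s)\big)\,ds,\qquad\lambda=\Big(\frac{\bar r}{1+\eps s}\Big)^{1/2}.$$
The function $\lambda^{D+1+j}p_j\circ\delta_\lambda\in\cS$ has parity $j$ and depends smoothly on the parameter $\eps s\in[-\frac12,\frac12]$. Its Taylor terms are $(\eps s)^ip_{j,i}$, with $p_{j,i}\in\cS$ of parity $j$, and the remainder of order $i$ is $O(\eps^i(1+|s|)^{-2})$. Finally, $\int_\R s^ip_{j,i}(\cdot,s)\,ds$ is a Schwartz function of parity $i+j$. This gives \eqref{edge}. The term $i=j=0$ gives $\Psi_0$.
\end{proof}

\subsection{Flows with a coding}
We return to the setting of the introduction. Let $\dist$ be the lift to $\tilde\Omega$ of a Riemannian distance (for billiards it will be modified along the boundary). Orbits are assumed to be uniformly Lipschitz curves for $\dist$.

A \emph{coding} consists of $(A,\nu,r)$ satisfying (H1)--(H3) with $\inf r>0$, a map $\psi:A\to\Gamma$, and a map $\pi:Y\to\tilde\Omega$ with bounded range, defined almost everywhere. We require that $\tilde\Phi_{r(y)}\pi(y)=\psi(y_0)\pi(Ty)$ and that
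\begin{equation}\label{shadow}
\dist\big(\tilde\Phi_s\pi(y),\tilde\Phi_s\pi(y')\big)\le Cd_\theta(y,y')\qquad(y_0=y_0',\ 0\le s\le r(y)).
\end{equation}
We also require that $\mathfrak m\ll\tilde\mu$, where $\mathfrak m$ is the image of $d\nu\,ds$ on $\{0\le s<r(y)\}$ under $(y,s)\mapsto\tilde\Phi_s\pi(y)$. The \v Svarc--Milnor lemma then gives $|\psi(a)|\le C\ell(a)$. We use two more conditions. The second one says that there is no drift.
\begin{enumerate}
\item[(E)] For every subgroup $\Gamma_1\subset\Gamma$, every flow invariant function in $L^2(\Gamma_1\backslash\tilde\Omega)$ is constant.
\item[(Z)] For every subgroup $\Gamma_1$ of finite index and every homomorphism $\chi:\Gamma_1\to\R$, we have $\int_{\Gamma_1\backslash\tilde\Omega}(u_\chi\circ\tilde\Phi_1-u_\chi)\,d\tilde\mu=0$.
\end{enumerate}
Here $u_\chi$ is any smooth function on $\tilde\Omega$ with $u_\chi\circ\gamma=u_\chi+\chi(\gamma)$ for $\gamma\in\Gamma_1$. The integral does not depend on its choice.

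We call a compactly supported $f$ \emph{regular} if $f\in L^q(\tilde\mu)$ for some $q>2$ and there are functions $f_\eps$, $0<\eps<1$, supported in a fixed compact set, such that
$$\|f-f_\eps\|_2\le C\eps^c,\qquad\|f_\eps\|_\infty+\Lip_{\dist}(f_\eps)\le C/\eps .$$
We call $f$ \emph{smooth along the flow} if its derivatives of all orders along the flow exist and are bounded.

\begin{theorem}\label{thm:flow}
Assume that there is a coding and that {\rm(E)} holds. Let $f,g$ be regular. If $\beta>0$, assume that one of them is smooth along the flow.

{\rm(a)} If $D=\infty$, then $C_t(f,g\circ\gamma^{-1})=O(t^{-\infty})$ uniformly in $\gamma\in\Gamma$. If {\rm(Z)} fails, then $C_t(f,g)=O(t^{-\infty})$.

{\rm(b)} If $D<\infty$ and {\rm(Z)} holds, there is a torsion-free nilpotent subgroup $\Gamma_0$ of finite index, independent of $f,g$, such that $C_t(f,g\circ\gamma^{-1})$ has the expansion \eqref{edge}, uniformly in $\gamma\in\Gamma_0$, with
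$$\Psi_0=\frac{\tilde\mu(f)\tilde\mu(g)}{\tilde\mu(\Gamma_0\backslash\tilde\Omega)}\,\Psi .$$
In particular \eqref{goal} holds for every $K$.
\end{theorem}

\begin{proof}
{\bf Step 1: The group of a coding.}
Let $\Gamma_0$ be generated by $\psi(A)$. The projection of $\mathfrak m$ to $\Gamma_0\backslash\tilde\Omega$ is finite, invariant and absolutely continuous. Applying (E) to the truncations of its density, we see that the density is constant. So $\Gamma_0$ has finite index, and
\begin{equation}\label{meas}
\sum_{\gamma\in\Gamma_0}\gamma_*\mathfrak m=c_0\tilde\mu,\qquad c_0=\bar r/\tilde\mu(\Gamma_0\backslash\tilde\Omega).
\end{equation}
Thus $\Gamma_0$ has growth degree $D$, and (H4) holds for $\Gamma_0$. Let $\chi:\Gamma_0\to\R$ be a homomorphism. Along the orbit of $\pi(y)$, the increment of $u_\chi$ in time $r_n(y)$ is $\chi(\psi_n(y))+O(1)$. By the ergodic theorem, $\nu(\chi\circ\psi)$ is a positive multiple of the integral in (Z).

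{\bf Step 2: Passing to a subgroup.}
Let $\Gamma_1$ be a normal subgroup of finite index in $\Gamma_0$. We construct a coding whose group is contained in $\Gamma_1$. Let $n(y)$ be the least $n\ge1$ with $\psi_n(y)\in\Gamma_1$. From each coset, some word of bounded length leads to $\Gamma_1$, with conditional probability bounded below. So $n(y)$ has exponential tails. The map $T^{n(y)}$ is a first return map of the skew product on $Y\times\Gamma_0/\Gamma_1$. Hence it preserves $\nu$, and it is the full shift on the alphabet of first return words. We take $r_{n(y)}$ and $\psi_{n(y)}$ as the new roof and cocycle, and we keep $\pi$.

If $y,y'$ agree in the new symbols of index $|i|<k$, then for $0\le j<n(y)$
\begin{equation}\label{induce}
d_\theta(T^jy,T^jy')\le\theta^{k+\min(j,\,n(y)-1-j)}.
\end{equation}
Summing over $j$ gives the regularity in (H2) and \eqref{shadow}. Condition (H1) follows from bounded distortion, and the moments of the roof are finite by H\"older's inequality. The function $\Delta$ is unchanged, since its terms are only regrouped. The new $\mathfrak m$ is a sum of translates of parts of the old one. So we have a coding, and Step 1 applies to it.

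If $D<\infty$, we can therefore assume that $\Gamma_0$ is torsion-free nilpotent. If (Z) holds, $\psi$ is centered. If (Z) fails for some subgroup, we take $\Gamma_0$ inside that subgroup, and $\psi$ is not centered.

{\bf Step 3: Lifting the observables.}
Let $\upsilon$ be a smooth nondecreasing function, equal to $0$ for $s\le0$ and to $1$ for $s\ge\inf r$. For $\gamma\in\Gamma_0$ put
$$f^\flat(y,\gamma,s)=\big(\upsilon(s)-\upsilon(s-r(y))\big)\,f\big(\gamma\tilde\Phi_s\pi(y)\big).$$
The images of the first factor under the powers of $\tilde T$ form a partition of unity. By \eqref{meas},
$$C_t(f^\flat,g^\flat;\gamma)=c_0\,C_t(f,g\circ\gamma^{-1}),\qquad\int f^\flat=c_0\tilde\mu(f),\qquad\|f^\flat\|_p\le C\|f\|_p .$$
The bound \eqref{shadow} extends to $s\le r(y)+\inf r$: this is trivial if $y_1\ne y_1'$, and otherwise we apply \eqref{shadow} to $Ty$ and $Ty'$. So the orbit segments issued from $[a]$ stay within a bounded distance of one curve of length $C\ell(a)$. This gives the support condition. Next,
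$$\|\partial_sf_\eps^\flat\|_2\le C/\eps,\qquad\|f_\eps^\flat-\E_kf^\flat_\eps\|_2\le C\theta^k/\eps .$$
Taking $\eps=e^{-ck}$ with a small $c$, we obtain \eqref{reg} for $f^\flat$. If $f$ is smooth along the flow, then $f^\flat$ is smooth in $s$. So Theorem \ref{thm:two} applies. Finally $\Psi_j(e)=0$ for odd $j$, by parity, which gives \eqref{goal}.
\end{proof}

\section{Mixing expansion for covers of Sinai billiards}\label{sec:bill}

\subsection{Sinai billiards}
Let $\mathcal Q$ be the torus $\mathbb T^2$ with finitely many open convex scatterers removed. Their closures are disjoint, and their boundaries are $C^3$ with positive curvature. We assume that the horizon is finite. Let $\Phi_t$ be the billiard flow on $\Omega=\mathcal Q\times S^1$, and $\mu$ the normalized Lebesgue measure. Let $\tilde{\mathcal Q}$ be any connected regular cover of $\mathcal Q$, with deck group $\Gamma$, and $\tilde\Omega=\tilde{\mathcal Q}\times S^1$. The periodic Lorentz gas is such a cover, with $\Gamma=\Z^2$. As $\pi_1(\mathcal Q)$ is free of rank at least $2$, every group with two generators occurs.

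We let $\dist$ be the path pseudo-distance obtained by collapsing each circle $\{q\}\times S^1$ with $q\in\partial\tilde{\mathcal Q}$. Orbits are then Lipschitz curves. Fix a smooth compactly supported $\vartheta$ with $\sum_\gamma\vartheta\circ\gamma^{-1}=1$, and put
\begin{equation}\label{norm}
\|f\|_{\eta,m}=\sum_{\gamma\in\Gamma}(1+|\gamma|)^m\,\|\vartheta\cdot(f\circ\gamma)\|_{H^\eta}.
\end{equation}
Here $H^\eta$ is the usual Sobolev space, with no condition at the boundary. For small $\eta$ it contains, locally, the H\"older functions of a given exponent and the indicators of domains with piecewise smooth boundary. The weight $m=2K$ below is the one used in \cite{DNP}.

\begin{theorem}\label{thm:bill}
Let $\eta>0$, let $K\ge0$ be an integer, and assume that $\|f\|_{\eta,2K}$ and $\|g\|_{\eta,2K}$ are finite.

{\rm(a)} If $D=\infty$, then $C_t(f,g)=O(t^{-\infty})$.

{\rm(b)} If $D<\infty$, then
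$$C_t(f,g)=\sum_{k=0}^K\mathfrak C_k(f,g)\,t^{-\frac D2-k}+o\big(t^{-\frac D2-K}\big).$$
The forms $\mathfrak C_k$ are bilinear, $|\mathfrak C_k(f,g)|\le C\|f\|_{\eta,2k}\|g\|_{\eta,2k}$, and $\mathfrak C_0(f,g)=\mathfrak c_0\,\tilde\mu(f)\tilde\mu(g)$ with $\mathfrak c_0>0$. For compactly supported $f,g$, the uniform expansion of Theorem \ref{thm:flow}{\rm(b)} holds.
\end{theorem}

\subsection{Young towers}
Let $\mathcal F$ be the collision map. We refer to its smooth invariant measure as area. We use the following facts from \cite[Section 8]{Y}; see also \cite[Section 3.2]{DNP}. There is a hyperbolic product set $\mathcal R$ of positive area, contained in a small solid rectangle away from grazing collisions. Up to a null set, it is a disjoint union of $s$-subsets $\mathcal R_a$, and each $\mathcal R_a$ is mapped by an iterate $\mathcal F^{n_a}$ onto a $u$-subset of $\mathcal R$. Stable leaves contract forward, and unstable leaves backward, at a uniform exponential rate. The quotient of the return map by the stable leaves has full branches and satisfies (H1). The return time has exponential tails, and the invariant measure of the tower projects to the area.

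Let $(Y,\nu)$ be the natural extension of the quotient map. Let $\pi(y)$ be the point with itinerary $y$ in a fixed lift of $\mathcal R$. Let $r(y)$ be the duration of its next $n_{y_0}$ free flights. The lift of $\mathcal R_a$ returns to a single translate of the lift of $\mathcal R$, and this defines $\psi(a)$. The statement about the tower measure gives $\mathfrak m\ll\tilde\mu$.

Suppose that $y,y'$ agree at the indices $|i|<k$, and compare both with $[y,y']$. Their $j$-th collisions, $0\le j\le n_{y_0}$, are at distance at most $C\lambda^{k+\min(j,\,n_{y_0}-j)}$, with $\lambda<1$. The free flight time is $\frac12$-H\"older along stable and unstable leaves. So the times, positions and directions of all these collisions differ by $O(\lambda^{k/2})$. For $\theta$ close enough to $1$, this gives \eqref{shadow} and (H2), with $r$ extended to $Y$ by continuity. To have a coding, it remains to prove (H3).

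\subsection{Condition (H3) for Sinai billiards}
\begin{lemma}
The law of $|\Delta|$ under $\nu\otimes\nu$ is absolutely continuous. Hence {\rm(H3)} holds with $\beta=0$.
\end{lemma}

\begin{proof}
Up to normalization, $|\Delta(y,y')|$ is the area of the solid rectangle bounded by the stable and unstable leaves of $p=\pi(y)$ and $p'=\pi(y')$ (\cite[Lemma 5.1]{KM}, \cite[Section 6.11]{CM}). Since $\pi_*\nu$ is absolutely continuous, we may let $p,p'$ be distributed according to the area on $\mathcal R$. By absolute continuity of the holonomies, this measure is equivalent to a product $m^s\otimes m^u$ of nonatomic measures on the ordered sets of stable and of unstable leaves.

Fix $p$ and the stable leaf of $p'$. For almost every choice, the stable leaves between those of $p$ and $p'$ have positive $m^s$-measure. Let $m$ be the projection, to the set of unstable leaves, of the area on the part of $\mathcal R$ between these two stable leaves. Then $m$ is equivalent to $m^u$. Let $a(U)$ be the signed area of the rectangle when $p'$ lies on the unstable leaf $U$. The function $a$ is monotone, and $|a(U)-a(U')|\ge m([U,U'])$. Thus $a_*m$ is bounded by Lebesgue measure, and $a_*m^u$ is absolutely continuous. The first claim follows from Fubini's theorem. By the Riemann--Lebesgue lemma, $\|e^{i\xi\Delta}-1\|_2^2\to2$ as $|\xi|\to\infty$.
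\end{proof}

\subsection{Proof of Theorem \ref{thm:bill}}\label{sec:proof}
\emph{Condition {\rm(E)}.} This is Hopf's argument. It suffices to consider the collision map of the connected table $\Gamma_1\backslash\tilde{\mathcal Q}$. For a continuous compactly supported $u$, the forward and backward ergodic averages both converge almost everywhere to the projection $u^*$ of $u$ onto the invariant $L^2$ functions. So, off a null set, $u^*$ is constant on stable and on unstable manifolds.

By Sinai's local ergodic theorem \cite[Chapter 6]{CM}, every non-grazing collision outside a countable set has a neighborhood in which almost any two points are joined by a chain of nearby stable and unstable manifolds, with corners outside a prescribed null set. This statement is local, so it holds on the cover. Hence $u^*$ is constant over each boundary component. If the components are split into two nonempty classes, then a shortest path between the classes is a free flight normal to the boundary at both ends, and the flights near it also join the two classes. So $u^*$ is constant. The functions $u^*$ are dense among the invariant ones, and (E) follows.

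\emph{Condition {\rm(Z)}.} Choose $u_\chi$ depending only on the position. Reversing the velocity preserves $\tilde\mu$ and $u_\chi$, and conjugates $\tilde\Phi_1$ to $\tilde\Phi_{-1}$. So the integral in (Z) equals its opposite.

\emph{Compact support.} A compactly supported $f\in H^\eta$ lies in some $L^q$ with $q>2$. Cutting it off near the boundary and mollifying, at a scale that is a small power of $\eps$, shows that $f$ is regular. For a fixed support, the constants are $O(\|f\|_{H^\eta})$. Thus Theorem \ref{thm:flow} applies, and its bounds are proportional to $\|f\|_{H^\eta}\|g\|_{H^\eta}$.

\emph{General case.} By a partition of unity, $f=\sum_{\gamma\in\Gamma_0}f_\gamma\circ\gamma^{-1}$, where the $f_\gamma$ are supported in a fixed compact set and $\sum(1+|\gamma|)^{m}\|f_\gamma\|_{H^\eta}\le C\|f\|_{\eta,m}$. Decompose $g$ in the same way. Then
\begin{equation}\label{sum}
C_t(f,g)=\sum_{\gamma',\gamma''}C_t(f_{\gamma'},g_{\gamma''}\circ\gamma^{-1}),\qquad\gamma=\gamma'^{-1}\gamma''.
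\end{equation}
This gives (a). For (b), use \eqref{edge} with $n=2K+1$, and expand $\Psi_j$ at $e$ up to weighted degree $2K-j$. With $\varrho=(1+|\gamma|)/\sqrt t$, the remainder is $O(\varrho^{2K-j}\min(1,\varrho))$. By parity, only degrees congruent to $j$ modulo $2$ occur. So each term of \eqref{sum} equals
$$\|f_{\gamma'}\|_{H^\eta}\|g_{\gamma''}\|_{H^\eta}\Big(\sum_{k\le K}b_k\,t^{-\frac D2-k}+O\big(t^{-\frac D2-K}(1+|\gamma|)^{2K}\min(1,\varrho)\big)\Big),$$
where $b_k$ does not depend on $t$ and $|b_k|\le C(1+|\gamma|)^{2k}$. Dominated convergence proves (b), with $\mathfrak c_0=\Psi(e)/\tilde\mu(\Gamma_0\backslash\tilde\Omega)$. \qed

\section{Geodesic flows and other Anosov flows}\label{sec:geo}

In this section $\Phi_t$ is a transitive $C^\infty$ Anosov flow on a closed connected manifold $\Omega$, and $\tilde\Omega$ is any connected regular cover. The norms are given by \eqref{norm}.

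\begin{theorem}\label{thm:contact}
Let $\Phi_t$ be a contact Anosov flow, for instance the geodesic flow of a compact manifold of negative curvature, and let $\mu$ be the contact volume. Then all the conclusions of Theorem \ref{thm:bill} hold.
\end{theorem}

\begin{theorem}\label{thm:anosov}
Assume that the strong stable and strong unstable foliations are not jointly integrable. Let $\mu$ be the equilibrium state of a H\"older potential. Let $f,g$ be H\"older and compactly supported, and let one of them be smooth along the flow. If $D<\infty$ and {\rm(Z)} holds, then \eqref{goal} holds for every $K$, with $\mathfrak C_0(f,g)=\mathfrak c_0\,\tilde\mu(f)\tilde\mu(g)$ and $\mathfrak c_0>0$. In all other cases $C_t(f,g)=O(t^{-\infty})$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:contact} and \ref{thm:anosov}]
{\bf Step 1: The coding.}
By \cite{B,BR} there is a Markov section made of small closed rectangles, each the closure of its interior in a smooth transversal. It represents $(\Phi_t,\mu)$ as a suspension, with H\"older roof, over a transitive subshift of finite type with a Gibbs measure. Fix one rectangle $\mathcal R$ and a lift of it. The first return map to $\mathcal R$ is the full shift on the alphabet of first return loops, and the return time has exponential tails. Each loop $a$ determines a deck transformation $\psi(a)$. Summing as in \eqref{induce}, we obtain (H1), (H2) and \eqref{shadow}. The function $\Delta$ is the usual temporal distance of two points of $\mathcal R$.

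The measure $\mu$ has full support and local product structure \cite{Ha}. So the functions $u^*$ of Section \ref{sec:proof}, now defined by averaging along the flow, are almost everywhere locally constant. This gives (E). Compactly supported H\"older functions are regular. By Theorem \ref{thm:flow} and the last two parts of Section \ref{sec:proof}, it remains to prove (Z) and (H3) with $\beta=0$ in the contact case, and (H3) with some $\beta$ in general.

{\bf Step 2: Contact flows.}
Let $\alpha$ be the contact form and $\dim\Omega=2n+1$. The form $du_\chi$ descends to the closed manifold $\Gamma_1\backslash\tilde\Omega$. The integral in (Z) is proportional to $\int du_\chi\wedge(d\alpha)^n$, which vanishes by Stokes' theorem.

The measure $\pi_*\nu$ is a smooth volume on $\mathcal R$. The form $\alpha$ vanishes on the strong leaves. So, by Stokes' theorem, $\pm\Delta(p,p')$ is the $d\alpha$-area of a quadrilateral with corners $p,[p,p'],p',[p',p]$ and with sides in the stable and unstable leaves of the transversal (compare \cite[Appendix B]{Li}). In a chart, as $\delta\to0$,
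$$\Delta(p,p+\delta v)=\pm\delta^2\,d\alpha_p(v^s,v^u)+o(\delta^2),$$
where $v^s,v^u$ are the stable and unstable components of $v$. The quadratic form $v\mapsto d\alpha_p(v^s,v^u)$ is nonzero. Choose $p$ uniformly in a small ball inside $\mathcal R$, and $v$ uniformly in the unit ball. Put $\delta=|\xi|^{-1/2}$ and $p'=p+\delta v$. By dominated convergence, the mean of $|e^{i\xi\Delta(p,p')}-1|^2$ has a positive limit as $|\xi|\to\infty$.

On the other hand, for every $o\in\mathcal R$,
$$\Delta(p,p')=\Delta(o,p)+\Delta(o,p')-\Delta(o,[p,p'])-\Delta(o,[p',p]).$$
The pair $(p,p')$ has density at most $C\delta^{-2n}1_{\{|p-p'|\le C\delta\}}$. So does the pair $([p,p'],[p',p])$. Indeed, by (H1), this exchange preserves $\nu\otimes\nu$ up to a bounded factor, and it changes the distance between the two points by a bounded factor. Hence each of the four points has a bounded density. Choosing $o$ independently according to $\pi_*\nu$, we find that the mean above is at most $C\|e^{i\xi\Delta}-1\|^2_{L^2(\nu\otimes\nu)}$. This is (H3) with $\beta=0$.

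{\bf Step 3: The general case.}
We show that (H3) holds for a suitable $\mathcal R$. There is a small transversal box $B^s\times B^u$, with compact connected factors, on which the temporal distance $\Delta(a,a';b,b')$ does not vanish identically. Here $a,a'\in B^s$ and $b,b'\in B^u$, and $\Delta$ is an additive cocycle in each pair. Projected along the flow, the nearby rectangles cover this box by finitely many closed product sets. So $B^s$ and $B^u$ are finite unions of closed sets $B^s_i$ and $B^u_j$, such that each $B^s_i\times B^u_j$ lies in the projection of a single rectangle.

Suppose that $\Delta$ vanished whenever $a,a'$ lie in the same $B^s_i$. As a function of $a'$ it would then take finitely many values, and so vanish identically by connectedness. Therefore there are $i$, points $a,a'\in B_i^s$ and $b\in B^u$ such that $b'\mapsto\Delta(a,a';b,b')$ is not constant. Its range is an interval, so the image of some $B_j^u$ contains an interval. Taking differences, we find a rectangle $\mathcal R$ such that $\Delta(\mathcal R\times\mathcal R)$ contains a neighborhood of $0$.

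For large $|\xi|$, there is thus a pair of points of $\mathcal R$ at which $e^{i\xi\Delta}=-1$. Since $\Delta$ is H\"older, $|e^{i\xi\Delta}-1|\ge1$ on a product of two cylinders of the subshift, of length $C\log|\xi|$. Their Gibbs measures are at least $|\xi|^{-C}$. This proves (H3).
\end{proof}

\appendix
\section{Some facts about heat kernels}\label{app:heat}

Let $\Lambda_2=\sum c_{ij}\bar Z_i\bar Z_j$, where the real matrix $(c_{ij})$ defines a positive definite form. This operator is a sum of squares of fields generating the Lie algebra of $\hat\G_\infty$, plus a field of weight $2$. It generates a diffusion whose coordinates are iterated stochastic integrals, and so have all moments. We write $e^{\sigma\Lambda_2}u=u*h_\sigma$, with the convolution of $\hat\G_\infty$.

By H\"ormander's theorem \cite{Ho}, $h_\sigma(z)$ is smooth for $\sigma>0$. By Bony's maximum principle \cite{Bo} it is positive. Hypoellipticity and left invariance bound each left invariant derivative of $h_1$ at $z$ by $C\int_{1/2}^2\int_{zU}h_\sigma$, where $U$ is a fixed bounded neighborhood of the identity. The moment bounds then give $h_1\in\cS$.

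Put $\mathcal D_\lambda u=|\lambda|^{-D-1}u\circ\delta_{1/\lambda}$. If $E$ is homogeneous of weight $j$ and $\phi_R$ is given by \eqref{phi}, then for real $\lambda\ne0$
\begin{equation}\label{scale}
E\mathcal D_\lambda=\lambda^{-j}\mathcal D_\lambda E,\qquad h_{\lambda^2\sigma}=\mathcal D_\lambda h_\sigma,\qquad\phi_{|\lambda|R}=\mathcal D_\lambda\phi_R .
\end{equation}

\begin{lemma}\label{lem:heat}
Let $\Lambda$ have weight $\ge2$, with part $\Lambda_2$ of weight $2$. Let $B$ have weight $\ge0$, and let $N\ge1$. There are finitely many $q_j\in\cS$ of parity $j\ge0$ and, for each $R\ge1$, a $C^1$ curve $(u(\sigma))_{\sigma\ge0}$ in $\cS$ with $u(0)=B\phi_R$, such that the following holds. For every operator $E$ of weight $\ge i\ge0$,
\begin{equation}\label{A1}
\|Eu(\sigma)\|_\infty\le C(\sigma+R^2)^{-\frac{D+1+i}2},\qquad\|E(\partial_\sigma-\Lambda)u(\sigma)\|_\infty\le CR^{-N},
\end{equation}
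and, uniformly for $1\le R\le\tau^{1/4}$,
\begin{equation}\label{A2}
\Big\|E\Big(u(\tau)-\sum_j\tau^{-\frac{D+1+j}2}q_j\circ\delta_{\tau^{-1/2}}\Big)\Big\|_\infty=O(\tau^{-\infty}).
\end{equation}
If the part of $B$ of weight $0$ is a constant $b$, then $q_0=bh_1$.
\end{lemma}

\begin{proof}
Let $\Lambda_i$ and $B_i$ be the homogeneous parts, and let $\phi_0$ be the Dirac mass at the identity. Define
$$u_j(\sigma,R)=\sum\int_{\sigma_0+\dots+\sigma_m=\sigma}e^{\sigma_0\Lambda_2}\Lambda_{i_1}e^{\sigma_1\Lambda_2}\cdots\Lambda_{i_m}e^{\sigma_m\Lambda_2}B_{i_0}\phi_R\,d\sigma_1\cdots d\sigma_m .$$
All $\sigma_l$ are nonnegative. The finite sum is over $m\ge0$, $i_0\ge0$ and $i_1,\dots,i_m\ge3$ with $i_0+\sum_{l\ge1}(i_l-2)=j$. Then $u_j(0,R)=B_j\phi_R$ and $\partial_\sigma u_j=\sum_{i=2}^{j+2}\Lambda_iu_{j+2-i}$. By \eqref{scale},
\begin{equation}\label{hom}
u_j(\lambda^2\sigma,|\lambda|R)=\lambda^{-j}\mathcal D_\lambda u_j(\sigma,R).
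\end{equation}

Call a family of distributions \emph{tame} if it has the form $\sum_lE_lm_l$, with finitely many fixed operators $E_l$ and with signed measures $m_l$ whose absolute moments of each order are bounded. Bounded subsets of $\cS$ are tame, and differential operators preserve tameness. After absorbing polynomials into the $m_l$, we may take the $E_l$ right invariant on $\hat\G_\infty$. They then commute with $e^{\sigma\Lambda_2}$. So, uniformly in $\sigma\le1$, the operators $e^{\sigma\Lambda_2}$ preserve tame families and bounded subsets of $\cS$. For $c\le\sigma\le1$ they map tame families to bounded subsets of $\cS$.

The family $\phi_R$, $0\le R\le1$, is tame. If $\sigma+R^2=1$, then either $R$ or one of the $\sigma_l$ is bounded below. Hence the functions $u_j(\sigma,R)$ with $\sigma+R^2=1$ are bounded in $\cS$. By \eqref{hom}, for $R\ge1$ and $E$ of weight $\ge i$,
$$\|Eu_j(\sigma,R)\|_\infty\le C(\sigma+R^2)^{-(D+1+i+j)/2}.$$
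Take $N'\ge N$ larger than all the weights in $B$, and put $u=\sum_{j<N'}u_j$. Then $(\Lambda-\partial_\sigma)u$ is the sum of the terms $\Lambda_iu_j$ with $j<N'\le i+j-2$. This proves \eqref{A1}.

The function $\phi_R$ has integral $1$, and its other moments vanish. By Taylor's formula with integral remainder, the family $R^{-n}(\phi_R-\phi_0)$, $0<R\le1$, is tame for every $n$. So $u_j(1,R)=q_j+O(R^n)$ in $\cS$, where $q_j=u_j(1,0)$. Now \eqref{hom} with $\lambda=\sqrt\tau$ gives \eqref{A2}, and with $\lambda=-1$ it gives the parity of $q_j$.
\end{proof}

\section{Correlation functions of continuous observables}\label{app:cont}

The next lemma shows that positive regularity cannot be replaced by continuity.

\begin{lemma}
In the setting of Theorem \ref{thm:bill} or \ref{thm:contact}, let $D<\infty$, and let $\eps_t>0$ tend to $0$. There are continuous compactly supported $f,g$ such that $t^{D/2}C_t(f,g)-\mathfrak c_0\tilde\mu(f)\tilde\mu(g)$ is not $O(\eps_t)$.
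\end{lemma}

\begin{proof}
Suppose otherwise, and let $U$ be a small open ball. By the uniform boundedness principle, for integers $t\ge1$ this quantity is at most $C\eps_t\|f\|_\infty\|g\|_\infty$, for all continuous $f,g$ vanishing outside $U$. The bound extends to bounded measurable functions on $U$. Let $f$ take the values $\pm1$ on $U\cap\tilde\Phi_{-t}U$, vanish elsewhere, and have integral zero. Let $g=f\circ\tilde\Phi_{-t}$. Then $C_t(f,g)=C_t(1_U,1_U)$. So $t^{D/2}C_t(1_U,1_U)\le C\eps_t$, whereas the left side tends to $\mathfrak c_0\tilde\mu(U)^2>0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} Aaronson, J., Denker, M., Local limit theorems for partial sums of stationary sequences generated by Gibbs--Markov maps, {\it Stoch. Dyn.} {\bf 1} (2001) 193--237.
\bibitem{Al} Alexopoulos, G., Random walks on discrete groups of polynomial volume growth, {\it Ann. Probab.} {\bf 30} (2002) 723--801.
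\bibitem{BDL} Baladi, V., Demers, M., Liverani, C., Exponential decay of correlations for finite horizon Sinai billiard flows, {\it Invent. Math.} {\bf 211} (2018) 39--177.
\bibitem{BB} B\'enard, T., Breuillard, E., Local limit theorems for random walks on nilpotent Lie groups, arXiv:2304.14551.
\bibitem{Bo} Bony, J.-M., Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, {\it Ann. Inst. Fourier} {\bf 19} (1969) 277--304.
\bibitem{B} Bowen, R., Symbolic dynamics for hyperbolic flows, {\it Amer. J. Math.} {\bf 95} (1973) 429--460.
\bibitem{BR} Bowen, R., Ruelle, D., The ergodic theory of Axiom A flows, {\it Invent. Math.} {\bf 29} (1975) 181--202.
\bibitem{CLM} Ceki\'c, M., Lefeuvre, T., Mu\~noz-Thon, S., Decay of correlations on Abelian covers of isometric extensions of volume-preserving Anosov flows, arXiv:2603.06379.
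\bibitem{Ch} Chernov, N., Markov approximations and decay of correlations for Anosov flows, {\it Ann. of Math.} {\bf 147} (1998) 269--324.
\bibitem{CM} Chernov, N., Markarian, R., {\it Chaotic billiards}, Math. Surveys Monogr. {\bf 127}, AMS, 2006.
\bibitem{CG} Corwin, L., Greenleaf, F., {\it Representations of nilpotent Lie groups and their applications, Part I}, Cambridge Univ. Press, 1990.
\bibitem{DH} Diaconis, P., Hough, R., Random walk on unipotent matrix groups, arXiv:1512.06304.
\bibitem{Do} Dolgopyat, D., On decay of correlations in Anosov flows, {\it Ann. of Math.} {\bf 147} (1998) 357--390.
\bibitem{DNP} Dolgopyat, D., N\'andori, P., P\`ene, F., Asymptotic expansion of correlation functions for $\Z^d$ covers of hyperbolic flows, {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 58} (2022); arXiv:1908.11504.
\bibitem{DW} van den Dries, L., Wilkie, A., Gromov's theorem on groups of polynomial growth and elementary logic, {\it J. Algebra} {\bf 89} (1984) 349--374.
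\bibitem{GT1} Gomez, J., Terhesiu, D., Ratio limits and pressure function for group extensions of Gibbs Markov maps, arXiv:2507.08186.
\bibitem{GT2} Gomez, J., Terhesiu, D., On multidimensional infinite dihedral group extensions of Gibbs Markov maps, arXiv:2601.08961.
\bibitem{Gr} Gromov, M., Groups of polynomial growth and expanding maps, {\it Publ. Math. IH\'ES} {\bf 53} (1981) 53--73.
\bibitem{GLW} Guedes Bonthonneau, Y., Lefeuvre, T., Weich, T., The spectrum of Anosov representations, arXiv:2603.24519.
\bibitem{Ha} Haydn, N., Canonical product structure of equilibrium states, {\it Random Comput. Dynam.} {\bf 2} (1994) 79--96.
\bibitem{Ho} H\"ormander, L., Hypoelliptic second order differential equations, {\it Acta Math.} {\bf 119} (1967) 147--171.
\bibitem{Ka} Katsuda, A., Heat kernel and closed geodesic asymptotics for nilpotent coverings, arXiv:2607.13890.
\bibitem{KM} Kubo, I., Murata, H., Perturbed billiard systems II, Bernoulli properties, {\it Nagoya Math. J.} {\bf 81} (1981) 1--25.
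\bibitem{Li} Liverani, C., On contact Anosov flows, {\it Ann. of Math.} {\bf 159} (2004) 1275--1312.
\bibitem{Na} Namba, R., Edgeworth expansions for centered random walks on covering graphs of polynomial volume growth, arXiv:2011.13783.
\bibitem{OP} Oh, H., Pan, W., Local mixing and invariant measures for horospherical subgroups on abelian covers, arXiv:1701.02772.
\bibitem{Pe} P\`ene, F., Mixing and decorrelation in infinite measure: the case of the periodic Sinai billiard, {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 55} (2019) 378--411.
\bibitem{PT} P\`ene, F., Terhesiu, D., Strong mixing for the periodic Lorentz gas flow with infinite horizon, arXiv:2302.04254.
\bibitem{St} Stadlbauer, M., An extension of Kesten's criterion for amenability to topological Markov chains, {\it Adv. Math.} {\bf 235} (2013) 450--468.
\bibitem{VSC} Varopoulos, N., Saloff-Coste, L., Coulhon, T., {\it Analysis and geometry on groups}, Cambridge Univ. Press, 1992.
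\bibitem{Y} Young, L.-S., Statistical properties of dynamical systems with some hyperbolicity, {\it Ann. of Math.} {\bf 147} (1998) 585--650.
\end{thebibliography}
\end{document}
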